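\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Corollary}{Corollary}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Overlapping spectral types]{Overlap of absolutely continuous and point spectrum for analytic quasi-periodic Schr\"odinger operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the absolutely continuous spectrum and the pure point spectrum of an analytic quasi-periodic Schr\"odinger operator can overlap in a set of positive measure. On every torus of dimension at least three we give a dense set of explicit frequencies with the following property. For a prevalent small analytic potential, most of the density of states is carried by absolutely continuous spectrum, and yet, for almost every phase, eigenvalues with exponentially decaying eigenfunctions are dense in the whole spectrum. The separation of localized and extended states, which holds for typical one-frequency potentials, therefore fails with more frequencies. The proof combines approximation by resonant frequencies with a bound on the number of simultaneous resonances.
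\end{abstract}

\maketitle

\section{Introduction}

We study the operators on $\ell^2(\Z)$ given by
\begin{equation}\label{schro}
(H_{V,\alpha,\theta}u)_n=u_{n+1}+u_{n-1}+V(\theta+n\alpha)u_n .
\end{equation}
Here $\theta\in\T^d=\R^d/\Z^d$, and $1,\alpha_1,\dots,\alpha_d$ are independent over the rationals. The potential belongs to the space $C^\omega_h$ of real functions on $\T^d$ that extend holomorphically to $\max_i|\Im\theta_i|<h$ and continuously to the boundary. The supremum norm on this strip is $\|\cdot\|_h$.

The spectrum $\Sigma$ of \eqref{schro} does not depend on $\theta$. The absolutely continuous (ac) spectrum $\Sigma_{ac}$ and the pure point spectrum $\Sigma_{pp}$, which is the closure of the set of eigenvalues, are the same for almost every $\theta$. The density of states $\nu$ is the average over $\theta$ of the spectral measure of $\delta_0$. The transfer matrices and the Lyapunov exponent (LE) are
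\begin{gather*}
S_E(\theta)=\begin{pmatrix}E-V(\theta)&-1\\1&0\end{pmatrix},\qquad
S_E(\theta;n)=S_E(\theta+(n-1)\alpha)\cdots S_E(\theta),\\
L(E)=\lim_{n\to\infty}\frac1n\int_{\T^d}\ln\|S_E(\theta;n)\|\,d\theta=\int\ln|E-E'|\,d\nu(E').
\end{gather*}
The last equality is the Thouless formula. We refer to \cite{DF} for the general theory.

According to a principle that goes back to Mott \cite{Mott}, the localized and the extended states of a typical system occupy different ranges of energy, which meet only at mobility edges. For $d=1$ this is a consequence of Avila's global theory \cite{A1,A2,A3}. The subcritical energies form an open subset of $\Sigma$ on which the spectrum is purely ac. The LE is continuous \cite{BJ}, and almost every energy with $L=0$ is subcritical \cite{AFK}. Hence $\Sigma_{ac}\cap\Sigma_{pp}$ always has zero Lebesgue measure. Much more is true for a prevalent potential, whatever the irrational frequency: the spectrum splits into finitely many pieces separated by gaps, and on each piece either the spectrum is purely ac or $L>0$.

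This raises two questions for several frequencies. Does a typical analytic potential still have separated phases? Can $\Sigma_{ac}\cap\Sigma_{pp}$ have positive measure for some analytic quasi-periodic potential? We show that for every $d\ge3$ the first answer is no and the second is yes.

\subsection{Overlap of the spectral types}

There are many analytic quasi-periodic operators for which both $\Sigma_{ac}$ and $\Sigma_{pp}$ are non-empty. Bourgain \cite{Bou} found small two-frequency potentials with point spectrum near an edge of $\Sigma$ and ac spectrum elsewhere. One-frequency examples are due to Avila \cite{A1}, Zhang \cite{Zh} and Bjerkl\"ov--Krikorian \cite{BK}, and Wang--Xia--You--Zheng--Zhou \cite{WXYZZ} located the mobility edges exactly in several models. In these results the two types are found in different energy intervals. To our knowledge, no analytic example with an overlap of positive measure was known.

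We first make the word ``typical'' precise. Write $|k|=\sum_i|k_i|$ and $a_k=e^{-4\pi h|k|}$. Let $\xi_k,\xi_k'$ be independent standard Gaussian variables, and set
\begin{equation}\label{probe}
W(\theta)=\sum_{k\in\Z^d}a_k\bigl(\xi_k\cos2\pi\langle k,\theta\rangle+\xi'_k\sin2\pi\langle k,\theta\rangle\bigr).
\end{equation}
Almost surely $W\in C^\omega_h$. A property holds for \emph{typical} $V$ if it holds on a Borel set $\mathcal P\subset C^\omega_h$ such that $\PP(V_0+W\in\mathcal P)=1$ for every $V_0\in C^\omega_h$. Such a set is prevalent in the sense of \cite{HSY}, and in particular it is dense.

For a point of a torus, $\|x\|$ denotes the distance to $0$ in the supremum norm. We use three conditions on the frequency.
\begin{enumerate}
\item[(A1)] There are $c>0$ and $0<\tau<1$ such that $\|n\alpha\|\ge cn^{-\tau}$ for all $n\ge1$.
\item[(A2)] $\limsup_{|k|\to\infty}|k|^{-1}\ln\|\langle k,\alpha\rangle\|^{-1}=\infty$.
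\item[(A3)] There is $\sigma>1$ such that, for all large $x$, the interval $[x,x^\sigma]$ contains an integer $K$ with $\|\langle k,\alpha\rangle\|\ge e^{-\sqrt K}$ for $0<|k|\le K$. We call such $K$ \emph{admissible}.
\end{enumerate}
For $d\ge3$ they hold together on a dense subset of $\T^d$ (Lemma \ref{freq}). An example is
\[
\alpha=\Bigl(\sqrt[3]2,\ \sqrt[3]4,\ \sum_{j\ge1}q_j^{-1}\Bigr),\qquad q_1=2,\quad q_{j+1}=2^{q_j^2}.
\]

\begin{Theorem}\label{thmmain}
Let $d\ge3$, $h>0$, $0<\eta<1$, and let $\alpha$ satisfy {\rm(A1)--(A3)}. There is $\epsilon_0>0$ such that the following holds for typical $V\in C^\omega_h$ with $\|V\|_h<\epsilon_0$.
\begin{enumerate}
\item For almost every $\theta$, the eigenvalues of $H_{V,\alpha,\theta}$ with exponentially decaying eigenfunctions are dense in $\Sigma$.
\item There is a compact set $\mathcal G\subset\Sigma$ with $\nu(\mathcal G)>1-\eta$ on which, for every $\theta$, all solutions are bounded and the spectral measures are purely absolutely continuous.
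\end{enumerate}
In particular $\Sigma_{ac}\subset\Sigma_{pp}=\Sigma$, and $\Sigma_{ac}$ has positive Lebesgue measure.
\end{Theorem}

The two kinds of states are interlaced at all scales. The eigenvalues that we produce lie in the open set $\{L>0\}$, which is disjoint from $\Sigma_{ac}$, and they accumulate at every point of $\Sigma_{ac}$. In this sense every point of the ac spectrum is a mobility edge. Some Liouville condition is needed in Theorem \ref{thmmain}, because Eliasson's theory \cite{E} gives purely ac spectrum for small potentials at Diophantine frequencies.

\begin{Remark}
By Khintchine's transference principle, {\rm(A1)} and {\rm(A2)} are incompatible when $d=2$, and we leave this case open. We also do not decide whether $\{L=0\}\setminus\mathcal G$ carries singular spectrum.
\end{Remark}

The new statement is part (1). The existence of ac spectrum for small potentials at weakly Liouvillean frequency vectors is due to Hou--Wang--Zhou \cite{HWZ}, and part (2) is a variant of their result. Part (1) follows from the next two theorems, which require no smallness.

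\subsection{Localization at Liouvillean frequencies}

Bourgain and Goldstein \cite{BG} showed that positive LE implies localization outside a null set of frequencies. The excluded set contains all Liouvillean vectors. For $d=1$ this cannot be avoided, since (A2) rules out eigenvalues by Gordon's argument. With more frequencies and a typical potential, slow recurrence of the orbit is enough, however small the divisors $\langle k,\alpha\rangle$ may be.

\begin{Theorem}\label{thmloc}
Let $\alpha$ satisfy {\rm(A1)}. For typical $V\in C^\omega_h$ and almost every $\theta$, the spectrum of $H_{V,\alpha,\theta}$ in $\{L>0\}$ is pure point, with exponentially decaying eigenfunctions.
\end{Theorem}

\subsection{Density of positive Lyapunov exponents in the spectrum}

Avila \cite{A4} proved in great generality that positive exponents are dense. This gives no information inside $\Sigma$, because the LE is automatically positive in the gaps. Indeed, for small one-frequency potentials $L$ vanishes on all of $\Sigma$. Under (A1) and (A2) the situation is the opposite.

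\begin{Theorem}\label{thmdense}
Let $\alpha$ satisfy {\rm(A1)} and {\rm(A2)}. For typical $V\in C^\omega_h$, the set $\Sigma\cap\{L>0\}$ is open and dense in $\Sigma$.
\end{Theorem}

\subsection{Comments on the proofs}

Suppose that $\|\langle m,\alpha\rangle\|$ is extremely small, and move $\alpha$ to a frequency for which the resonance is exact. Then $t=\langle m,\theta\rangle$ is a conserved quantity, and the $m$-th Fourier mode of $V$ acts as a shift of the energy that depends on $t$. As $t$ varies, each gap edge sweeps an interval. This interval belongs to the spectrum for some $t$ and to a gap for others, so it consists of spectrum with positive averaged LE. Acting on an exactly resonant approximant through the resonant mode is a device of Anosov--Katok type; see \cite{AK}, and \cite{KXZ} for $\mathrm{SL}(2,\R)$ cocycles. Slowly moving band edges are also the source of singular spectrum in \cite{Bou,FK}.

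The difficulty is to return to $\alpha$. The swept interval might break into very thin bands on which $L=0$, as it does in the one-frequency case. We exclude this by proving that $\nu$ gives mass $O(r^{-1-\kappa})$ to intervals of length $e^{-r}$, for some $\kappa>0$. This is slightly better than the general log-H\"older bound, and it makes the logarithm in the Thouless formula uniformly integrable.

The estimate comes from (A1). Under this condition, any $N$ consecutive values of $W$ along an orbit contain an independent noise of subexponential size $e^{-CN^\tau}$. Consequently at most $d+1$ disjoint boxes can resonate at the same energy. Random potentials of this kind, and the bound on the number of resonances, were used by Chulaevsky \cite{Ch} and Chulaevsky--Sodin \cite{CS} to prove localization at strong coupling. Here we convert the bound into an eigenvalue count, which works at every coupling and replaces both multiscale analysis and large deviation estimates.

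\section{A lemma on Gaussian potentials}

In Sections 2--5 we assume (A1), and probabilities refer to $V=V_0+W$ with $V_0\in C^\omega_h$ fixed and arbitrary. We shall impose countably many Borel conditions on $V$. None of them refers to $V_0$ and each has probability one, so together they hold for typical $V$.

The letter $M$ denotes an integer that bounds both the supremum and the Lipschitz constant of $V$ on $\T^d$. For a finite interval $\Lambda\subset\Z$, we write $H_\Lambda(\theta)$ for the restriction of \eqref{schro} to $\Lambda$, and $\sigma_\Lambda(\theta)$ for its spectrum.

\begin{Lemma}\label{cov}
There is $C=C(\alpha,h)$ such that, for all $N\ge1$ and $\theta\in\T^d$, the covariance matrix of $(V(\theta+n\alpha))_{|n|\le N}$ is at least $\lambda_N^2\,\mathrm{Id}$, where $\lambda_N=e^{-CN^\tau}$.
\end{Lemma}

\begin{proof}
By (A1), the points $x_n=\theta+n\alpha$, $|n|\le N$, are $\rho$-separated with $\rho=c(2N)^{-\tau}$. For an integer $D\ge1$ put
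\[
\Phi(x)=\prod_{i=1}^d\Bigl(\frac{\sin\pi Dx_i}{D\sin\pi x_i}\Bigr)^{4d}.
\]
This is a product of powers of normalized Fej\'er kernels. Its Fourier coefficients are non-negative, have sum $\Phi(0)=1$, and vanish for $|k|>2d^2D$. Also $0\le\Phi(x)\le(2D\|x\|)^{-4d}$. A ball of radius $(s+1)\rho$ contains at most $(2s+3)^d$ of the points $x_n$. Thus, if $D=\lceil C_d/\rho\rceil$ with $C_d$ large,
\[
\sum_{n'\ne n}\Phi(x_n-x_{n'})\le\sum_{s\ge1}(2s+3)^d(2D\rho s)^{-4d}\le\frac12
\]
for every $n$. For a real vector $(u_n)$ we obtain
\begin{align*}
\operatorname{Var}\sum_nu_nV(x_n)&=\sum_ka_k^2\Bigl|\sum_nu_ne^{2\pi i\langle k,x_n\rangle}\Bigr|^2\\
&\ge e^{-16\pi hd^2D}\sum_{n,n'}u_nu_{n'}\Phi(x_n-x_{n'})\ge\frac12e^{-16\pi hd^2D}\sum_nu_n^2 .
\end{align*}
Since $D\le CN^\tau$, the lemma follows.
\end{proof}

\begin{Corollary}\label{wegner}
Fix $\theta$, $E\in\R$, $\delta>0$, and pairwise disjoint intervals $\Lambda_1,\dots,\Lambda_J\subset[-N,N]$ with $J\ge2$. With $C=C(\alpha,h)$,
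\begin{align}
\PP\bigl(\dist(E,\sigma_{\Lambda_i}(\theta))\le\delta\ \text{ for all }i\bigr)&\le(\delta e^{CN^\tau})^J,\label{weg1}\\
\PP\bigl(\dist(\sigma_{\Lambda_1}(\theta),\sigma_{\Lambda_2}(\theta))\le\delta\bigr)&\le\delta e^{CN^\tau}.\label{weg2}
\end{align}
\end{Corollary}

\begin{proof}
By Lemma \ref{cov}, the vector $(V(\theta+n\alpha))_{|n|\le N}$ has the law of $X+\lambda_Ng$, where $g$ is a standard Gaussian vector independent of $X$. Condition on $X$. The matrices $H_{\Lambda_i}$ are then independent.

The mean of $g$ over an interval $\Lambda$ has variance $1/|\Lambda|$. It is independent of the deviations from this mean, and it translates all the eigenvalues of $H_\Lambda$ by the same amount. Hence the conditional probability that $\dist(E,\sigma_\Lambda)\le\delta$ is at most $|\Lambda|^{3/2}\delta/\lambda_N$. This gives \eqref{weg1}. For \eqref{weg2}, condition also on $g|_{\Lambda_1}$ and sum over the eigenvalues of $H_{\Lambda_1}$.
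\end{proof}

\section{Counting resonances}

Fix $b\in(\tau,1)$, and put $\kappa=1/b-1>0$ and $\delta_N=e^{-N^b}$. An interval $\Lambda$ is \emph{$(E,N)$-resonant} at $\theta$ if $\dist(E,\sigma_\Lambda(\theta))\le\delta_N$.

\begin{Proposition}\label{few}
A typical $V$ has the following properties.
\begin{enumerate}
\item[(R1)] For all $N\ge N_0(V)$, all $\theta$ and all $E$, the interval $[-N,N]$ does not contain $d+2$ pairwise disjoint $(E,N)$-resonant intervals.
\item[(R2)] For almost every $\theta$, all $N\ge N_1(V,\theta)$ and all $E$, the interval $[-N,N]$ does not contain two disjoint $(E,N)$-resonant intervals.
\end{enumerate}
\end{Proposition}

\begin{proof}
It suffices to prove (R1) on the event that a given $M$ bounds $V$ and its Lipschitz constant. Take a $\delta_N$-net in $\T^d\times[-M-3,M+3]$ with at most $C_M\delta_N^{-d-1}$ points. If (R1) fails at scale $N$, then at some point $(\theta,E)$ of the net there are $d+2$ disjoint intervals with $\dist(E,\sigma_{\Lambda_i}(\theta))\le(M+2)\delta_N$. By \eqref{weg1}, the probability of this is at most
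\[
C_M\delta_N^{-d-1}(2N+1)^{2(d+2)}\bigl((M+2)\delta_Ne^{CN^\tau}\bigr)^{d+2}\le C'_Me^{-N^b+C'N^\tau}.
\]
This is summable in $N$, and the Borel--Cantelli lemma gives (R1).

For fixed $\theta$, by \eqref{weg2}, the conclusion of (R2) fails at scale $N$ with probability at most $2(2N+1)^4\delta_Ne^{CN^\tau}$. Now apply the Borel--Cantelli lemma and Fubini's theorem.
\end{proof}

From now on constants may depend on $V$, unless we say otherwise.

\begin{Lemma}\label{count}
Assume {\rm(R1)}. For all $r\ge r_0(V)$, all $\theta$ and $E$, and every finite interval $\Lambda$, the number of eigenvalues of $H_\Lambda(\theta)$ in $[E-e^{-r},E+e^{-r}]$ is at most $C(1+|\Lambda|r^{-1-\kappa})$.
\end{Lemma}

\begin{proof}
Let $N=\lfloor r^{1/b}\rfloor$, so that $e^{-r}\le\delta_N$. Let $I_1$ be the shortest $(E,N)$-resonant initial segment of $\Lambda$. Let $I_2$ be the shortest resonant initial segment of $\Lambda\setminus I_1$, and so on. Stop at $I_p$, where $p\ge0$, when the remainder has no resonant initial segment.

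Since (R1) holds for every phase, it applies to every translate of $[-N,N]$. So any $d+2$ consecutive segments $I_i$ have total length greater than $N$, and
\[
p\le(d+2)(1+|\Lambda|/N).
\]
Delete the last site of each $I_i$. By minimality, each of the remaining intervals is non-resonant. Thus $H_\Lambda(\theta)$ has a principal submatrix of size $|\Lambda|-p$ with no eigenvalue in $[E-\delta_N,E+\delta_N]$. By Cauchy interlacing, $H_\Lambda(\theta)$ has at most $p$ eigenvalues there.
\end{proof}

Define the truncated exponents
\[
L_r(E)=\int\ln\max\{|E-E'|,e^{-r}\}\,d\nu(E').
\]
By the Thouless formula and Fubini's theorem,
\begin{equation}\label{layer}
L_r(E)-L(E)=\int_r^\infty\nu\bigl((E-e^{-s},E+e^{-s})\bigr)\,ds .
\end{equation}

\begin{Corollary}\label{tail}
Assume {\rm(R1)}. Then $0\le L_r(E)-L(E)\le Cr^{-\kappa}$ for all $E$ and all $r\ge r_0$. In particular $L$ is continuous.
\end{Corollary}

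\begin{proof}
The normalized eigenvalue counting measures of $H_\Lambda(\theta)$ converge weakly to $\nu$ as $|\Lambda|\to\infty$. By Lemma \ref{count}, the integrand in \eqref{layer} is therefore at most $Cs^{-1-\kappa}$. The last assertion holds because each $L_r$ is continuous.
\end{proof}

\section{Anderson localization}

\begin{Proposition}\label{decay}
Assume {\rm(R1)}, and let $L(E)>0$. The following holds for all large $n$, all $N\in[n,7n]$, all $x\in\Z$ and all $\theta$. If $[x-n,x+n]$ is not $(E,N)$-resonant, then every solution of $H_{V,\alpha,\theta}u=Eu$ satisfies
\begin{equation}\label{poisson}
|u_x|\le e^{-\frac9{10}nL(E)}\bigl(|u_{x-n-1}|+|u_{x+n+1}|\bigr).
\end{equation}
\end{Proposition}

\begin{proof}
Put $\Lambda=[x-n,x+n]$ and $\epsilon=L(E)/30$. Let $E_i$ be the eigenvalues of $H_\Lambda(\theta)$. For $r\ge r_0$,
\[
\ln|\det(H_\Lambda-E)|=\sum_i\ln\max\{|E-E_i|,e^{-r}\}-\int_r^\infty\#\{i:|E-E_i|<e^{-s}\}\,ds .
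\]
The integrand vanishes for $s>N^b$, because $\Lambda$ is non-resonant. By Lemma \ref{count}, the integral is at most $C(N^b+|\Lambda|r^{-\kappa})$. Fix $r$ with $Cr^{-\kappa}<\epsilon/2$. By unique ergodicity, the first sum divided by $|\Lambda|$ converges to $L_r(E)\ge L(E)$, uniformly in $\theta$ and $x$. Since $N^b=o(n)$, we get for large $n$
\[
|\det(H_\Lambda-E)|\ge e^{2n(L(E)-\epsilon)} .
\]

On the other hand, unique ergodicity gives $\sup_\theta\|S_E(\theta;n)\|\le e^{n(L(E)+\epsilon)}$ for large $n$; see \cite{Fu}. For an interval $\Lambda'$ of $n$ sites, $\det(E-H_{\Lambda'})$ is an entry of such a transfer matrix. Cramer's rule now shows that $G_\Lambda=(H_\Lambda-E)^{-1}$ satisfies
\[
|G_\Lambda(x,x\pm n)|\le e^{n(L(E)+\epsilon)}e^{-2n(L(E)-\epsilon)}=e^{-\frac9{10}nL(E)} .
\]
Finally, $u_x=-G_\Lambda(x,x-n)u_{x-n-1}-G_\Lambda(x,x+n)u_{x+n+1}$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thmloc}.}
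Let $V$ satisfy (R1) and (R2), and let $\theta$ be as in (R2). By the theorem of Sch'nol and Berezanskii \cite{DF}, the spectral measures are carried by the energies that admit a non-zero polynomially bounded solution. So it suffices to show that such a solution $u$ decays exponentially when $L(E)>0$.

Choose $x_0\in\{0,1\}$ with $u_{x_0}\ne0$. For large $|x|$ put $n=\lfloor|x|/3\rfloor$ and $N=2|x|$. The intervals $[x_0-n,x_0+n]$ and $[x-n,x+n]$ are disjoint and lie in $[-N,N]$. The first is $(E,N)$-resonant, since otherwise \eqref{poisson} and the polynomial bound would contradict $u_{x_0}\ne0$. By (R2), the second is not resonant. Then \eqref{poisson} gives $|u_x|\le e^{-L(E)|x|/4}$ for all large $|x|$. \qed

\section{Density of positive Lyapunov exponents}

An open interval that meets $\Sigma$ is either contained in $\Sigma$ or contains the edge of a gap. We treat the two situations separately.

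\subsection{Intervals in the spectrum}

The next statement is close to the prevalence results of \cite{A4}. We give a direct proof for the measure \eqref{probe}.

\begin{Proposition}\label{nointerval}
For typical $V$, there is no open interval on which $L$ vanishes almost everywhere.
\end{Proposition}

\begin{proof}
It suffices to consider one bounded open interval $I$ with rational endpoints, and one value of $M$. In this proof constants depend only on $I$ and $M$. Let $\mathbb D$ be the open disc with diameter $I$, and let $E_0$ be its centre.

For a sequence $v\in[-M,M]^\Z$, let $H_v$ be the Schr\"odinger operator with potential $v$. For $\Im z>0$ put $G_v(z)=\langle\delta_0,(H_v-z)^{-1}\delta_0\rangle$. The function $\arg G_v-\pi/2$ is harmonic and bounded by $\pi/2$. Let $\mathcal Z$ be the set of $v$ for which its odd reflection across $I$ extends harmonically to $\mathbb D$. By normal families, $\mathcal Z$ is compact in the product topology.

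Kotani's theorem \cite{Ko,Si} states that, for almost every $\theta$, the diagonal Green's function of \eqref{schro} has purely imaginary boundary values at almost every $E$ with $L(E)=0$. These values are finite and non-zero almost everywhere. So if $L=0$ almost everywhere on $I$, the reflection principle gives $(V(\theta+n\alpha))_n\in\mathcal Z$ for almost every $\theta$. As $\mathcal Z$ is closed, this also holds for $\theta=0$.

\begin{Lemma}\label{determ}
If $v,v'\in\mathcal Z$ and $v_n=v'_n$ for $0<|n|\le N$, then $|v_0-v_0'|\le Ce^{-cN}$.
\end{Lemma}

\begin{proof}
Let $\mathbb D'$ be the closed disc concentric with $\mathbb D$ and of half the radius. Fix a small closed disc $\mathbb D''$ in the interior of $\mathbb D'\cap\{\Im z>0\}$. The function $\ln G_v$ extends holomorphically to $\mathbb D$ with imaginary part in $[0,\pi]$, and $c\le|G_v|\le C$ on $\mathbb D''$. Hence $1/G_v$ is holomorphic on $\mathbb D$, bounded by $C$ on $\mathbb D'$, and purely imaginary on $I$. The same is true for $v'$.

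In the upper half-plane $1/G_v=v_0-z-m_+-m_-$, where $m_\pm$ are the diagonal Green's functions at $\pm1$ of the restrictions of $H_v$ to $\pm n\ge1$. By the resolvent identity and the Combes--Thomas estimate, the functions $m_\pm$ for $v$ and for $v'$ differ by at most $Ce^{-cN}$ on $\mathbb D''$. So
\[
f=1/G_v-1/G_{v'}-(v_0-v_0')
\]
is bounded by $Ce^{-cN}$ on $\mathbb D''$ and by $C$ on $\mathbb D'$. The two-constants theorem gives $|f(E_0)|\le Ce^{-c'N}$. Since $\Re f(E_0)=v_0'-v_0$, the lemma follows.
\end{proof}

Now take $v_n=V(n\alpha)$ and condition on $(v_n)_{0<|n|\le N}$. By Lemma \ref{cov}, the conditional law of $v_0$ is Gaussian with variance at least $\lambda_N^2$. By Lemma \ref{determ}, the event $v\in\mathcal Z$ confines $v_0$ to an interval of length $Ce^{-cN}$. Hence $\PP(v\in\mathcal Z)\le Ce^{-cN}/\lambda_N$ for every $N$. Since $\tau<1$, this probability is zero.
\end{proof}

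\subsection{Edges of gaps}

By a gap we mean any connected component of $\R\setminus\Sigma$, bounded or not.

\begin{Proposition}\label{edge}
Assume {\rm(A1)} and {\rm(A2)}. For typical $V$, every neighbourhood of an endpoint of a gap contains some $E\in\Sigma$ with $L(E)>0$.
\end{Proposition}

\begin{proof}
By (A2) we can fix $m_j\in\Z^d$, with $|m_j|$ strictly increasing, such that $\varepsilon_j=\|\langle m_j,\alpha\rangle\|$ satisfies
\begin{equation}\label{fast}
|m_j|^{-1}\ln\varepsilon_j\longrightarrow-\infty .
\end{equation}
Changing one coordinate of $\alpha$ by at most $\varepsilon_j$, we get a frequency $\alpha^{(j)}$ with $\langle m_j,\alpha^{(j)}\rangle\in\Z$. The function $\langle m_j,\theta\rangle\in\T$ is constant along the orbits of $\alpha^{(j)}$. For $t\in\T$ define the compact set
\[
\Sigma_j(t)=\bigcup_{\langle m_j,\theta\rangle=t}\operatorname{spec}(H_{V,\alpha^{(j)},\theta}).
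\]
Let $\nu_j$ be the density of states for $\alpha^{(j)}$, averaged over all $\theta\in\T^d$. We write $d_H$ for the Hausdorff distance.

\begin{Lemma}\label{compare}
With $C=C(M,d)$, we have
\begin{enumerate}
\item $d_H(\Sigma_j(t),\Sigma_j(t'))\le C\|t-t'\|/|m_j|$;
\item $d_H\bigl(\Sigma,\bigcup_t\Sigma_j(t)\bigr)\le C\varepsilon_j^{1/2}$;
\item $|\int f\,d\nu-\int f\,d\nu_j|\le C\operatorname{Lip}(f)\,\varepsilon_j^{1/2}$ for every Lipschitz function $f$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), translate $\theta$ along a coordinate in which $m_j$ has its largest entry in absolute value.

Put $n=\lceil\varepsilon_j^{-1/2}\rceil$. On $[-n,n]$, the potentials generated by $\alpha$ and by $\alpha^{(j)}$ from the same phase differ by at most $Mn\varepsilon_j\le C/n$.

Part (2) is the argument of Avron--van Mouche--Simon \cite{AMS}. Let $E$ be in the spectrum of an operator $H$ from one of the two families. Multiplying an approximate eigenvector by a suitable translate of the tent function $(1-|\cdot|/n)_+$, we get $\psi\ne0$, supported in a translate of $[-n,n]$, with $\|(H-E)\psi\|\le C\|\psi\|/n$. The same vector satisfies such a bound for an operator from the other family.

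For (3), cut $\Z$ into blocks of $n$ sites. Each cut has rank two. So, for either frequency, the distribution function of the density of states is within $2/n$ of the averaged normalized counting function of $H_{[1,n]}(\theta)$. The ordered eigenvalues of these blocks for the two frequencies differ by at most $C/n$. All the measures involved are supported in $[-M-2,M+2]$, and (3) follows.
\end{proof}

We treat the left endpoint $E_0$ of a gap. Right endpoints are handled in the same way, with the order of the energy axis reversed. Choose a rational $E_*$ in the gap, and set
\[
e_j(t)=\max\bigl(\Sigma_j(t)\cap(-\infty,E_*]\bigr).
\]
By Lemma \ref{compare}, $\Sigma_j(t)\to\Sigma$ uniformly in $t$. So there is a rational $g>0$ such that $\dist(E_*,\Sigma_j(t))\ge g$ for all $t$ and all large $j$. Moreover, for large $j$ the function $e_j$ is well defined and $1$-Lipschitz, and $e_j\to E_0$ uniformly. The next lemma shows that this edge does move with $t$.

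\begin{Lemma}\label{sweep}
For typical $V$, every $E_*$ as above and all large $j$, we have $|e_j(0)-e_j(1/2)|\ge a_{m_j}^2$.
\end{Lemma}

\begin{proof}
Fix rational numbers $E_*$ and $g>0$, and write $m=m_j$. Let $\mathcal B_j$ be the event that the following conditions hold:
\begin{itemize}
\item $\Sigma_j(0)$ and $\Sigma_j(1/2)$ both meet $(-\infty,E_*]$ and are at distance at least $g$ from $E_*$;
\item $|\xi_m|\le|m|$;
\item $|e_j(0)-e_j(1/2)|<a_m^2$.
\end{itemize}
Condition on all the coefficients in \eqref{probe} except $\xi_m$. Adding $s$ to $\xi_m$ adds $sa_m\cos2\pi\langle m,\theta\rangle$ to $V$. This translates $\Sigma_j(0)$ by $sa_m$ and $\Sigma_j(1/2)$ by $-sa_m$.

Suppose that $\mathcal B_j$ holds for two values of $\xi_m$ that differ by $s$. For large $j$ we have $|s|a_m\le2|m|a_m<g$, so no point of either set crosses $E_*$. The difference $e_j(0)-e_j(1/2)$ therefore changes by exactly $2sa_m$, which forces $|s|<a_m$. Hence $\PP(\mathcal B_j)\le a_{m_j}$, and this is summable. Almost surely, only finitely many $\mathcal B_j$ occur, and $|\xi_{m_j}|\le|m_j|$ for all large $j$. There are countably many pairs $(E_*,g)$, so the lemma follows.
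\end{proof}

Fix $V$ satisfying (R1) and the conclusion of Lemma \ref{sweep}. For large $j$ put
\[
\ell=a_{m_j}^2,\qquad\delta=\varepsilon_j^{1/4}.
\]
By \eqref{fast}, $\delta$ is smaller than any fixed power of $\ell$ once $j$ is large. The constants below do not depend on $j$. Let $e_j$ attain its minimum at $t_0$. By Lemma \ref{sweep}, the interval
\[
\mathcal J=[e_j(t_0)+\ell/2,\ e_j(t_0)+\ell]
\]
is contained in the range of $e_j$, and so in $\bigcup_t\Sigma_j(t)$.

We first bound the exponent of the resonant system on $\mathcal J$. Let $E\in\mathcal J$ and $\|t-t_0\|\le\ell/4$. Then $e_j(t)\le E-\ell/4$, and $\Sigma_j(t)$ does not meet $(e_j(t),E_*+g)$. Thus $\dist(E,\Sigma_j(t))\ge\ell/4$. By the Combes--Thomas estimate, for every $\theta$ with $\langle m_j,\theta\rangle=t$ the equation $H_{V,\alpha^{(j)},\theta}u=Eu$ has a non-zero solution that decays at $+\infty$ at exponential rate at least $c\ell$. The Lyapunov exponent along the orbit of such a phase is therefore at least $c\ell$. These phases form a set of measure $\ell/2$, and the exponent is non-negative for all other phases. Applying the Thouless formula on each orbit closure of $\alpha^{(j)}$ and averaging, we get
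\[
\int\ln|E-E'|\,d\nu_j(E')\ge c\ell^2\qquad(E\in\mathcal J).
\]

Next we return to $\alpha$. Put $r=\ln(1/\delta)$. The function $\ln\max\{|E-\cdot|,\delta\}$ dominates $\ln|E-\cdot|$ and has Lipschitz constant $1/\delta$. By Lemma \ref{compare}(3),
\begin{equation}\label{Lr}
L_r(E)\ge c\ell^2-C\delta\qquad(E\in\mathcal J).
\end{equation}

It remains to remove the truncation at some point of $\Sigma$. The interval $\mathcal J$ contains at least $\ell/(10\delta)$ disjoint intervals of length $4\delta$. One of them, say $\mathcal J'$, has $\nu(\mathcal J')\le10\delta/\ell$. By Lemma \ref{compare}(2), there is $E\in\Sigma$ within distance $C\delta^2<\delta$ of the centre of $\mathcal J'$. Then $(E-\delta,E+\delta)\subset\mathcal J'$. Split the integral in \eqref{layer} at $R=\delta^{-1/2}>r$, and use Corollary \ref{tail} for the part beyond $R$. This gives
\[
L_r(E)-L(E)\le R\,\nu(\mathcal J')+CR^{-\kappa}.
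\]
Together with \eqref{Lr}, it yields
\[
L(E)\ge c\ell^2-C\delta-10\,\delta^{1/2}\ell^{-1}-C\delta^{\kappa/2}>0
\]
for large $j$. Since $\mathcal J$ shrinks to $E_0$ as $j\to\infty$, the proposition is proved.
\end{proof}

\subsection{Proof of Theorem \ref{thmdense}}

The set $\{L>0\}$ is open by Corollary \ref{tail}. Let $I$ be an open interval that meets $\Sigma$. If $I\subset\Sigma$, then $I$ contains a point of $\Sigma\cap\{L>0\}$ by Proposition \ref{nointerval}. Otherwise $I$ contains an endpoint of a gap, and Proposition \ref{edge} gives such a point. \qed

\section{Overlap of the spectral types}

We first check that the conditions on the frequency are compatible.

\begin{Lemma}\label{freq}
Let $d\ge3$, $q_1=2$, $q_{j+1}=2^{q_j^2}$, and
\[
\alpha'=(2^{1/d},2^{2/d},\dots,2^{(d-1)/d}),\qquad\omega=\sum_{j\ge1}q_j^{-1},\qquad\bar\alpha=(\alpha',\omega).
\]
Then every $\alpha\in\bar\alpha+\mathbb Q^d$ is rationally independent and satisfies {\rm(A1)--(A3)}.
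\end{Lemma}

\begin{proof}
The coordinates of $\alpha'$, together with $1$, form a basis of a real number field of degree $d$. By a classical theorem of Perron \cite[Chapter II]{Sch}, for $n\ge1$ and $k'\in\Z^{d-1}\setminus\{0\}$,
\[
\|n\alpha'\|\ge cn^{-1/(d-1)},\qquad\|\langle k',\alpha'\rangle\|\ge c|k'|^{1-d}.
\]
There are also odd integers $p_j$ with $1/q_{j+1}<\omega-p_j/q_j<2/q_{j+1}$.

Let $Q\ge1$ be an integer with $Q(\alpha-\bar\alpha)\in\Z^d$. Since $Q\|n\alpha\|\ge\|nQ\alpha'\|$, condition (A1) holds with $\tau=1/(d-1)$. The vectors $(0,\dots,0,Qq_j)$ give (A2).

We claim that, for large $j$,
\begin{equation}\label{div}
\|\langle k,\bar\alpha\rangle\|\ge1/q_{j+1}\qquad\text{whenever }0<|k|\le X:=q_{j+1}^{1/(2d)} .
\end{equation}
Write $k=(k',k_d)$. If $k'=0$ and $q_j$ divides $k_d$, then $\|k_d\omega\|=|k_d|(\omega-p_j/q_j)$. If $k'=0$ and $q_j$ does not divide $k_d$, then $\|k_d\omega\|\ge1/q_j-2X/q_{j+1}$. In both cases \eqref{div} holds. If $k'\ne0$, then
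\[
q_j\|\langle k,\bar\alpha\rangle\|\ge\|\langle q_jk',\alpha'\rangle\|-\frac{2q_jX}{q_{j+1}}\ge c(q_jX)^{1-d}-\frac{2q_jX}{q_{j+1}}\ge\frac{q_j}{q_{j+1}},
\]
because $(q_jX)^d=o(q_{j+1})$. This proves the claim.

Let $j$ be large and let $K\in[q_j^5,q_{j+1}^{1/(3d)}]$ be an integer. Applying \eqref{div} to $Qk$, we get
\[
\|\langle k,\alpha\rangle\|\ge Q^{-1}2^{-q_j^2}\ge e^{-\sqrt K}\qquad(0<|k|\le K).
\]
So $K$ is admissible. Given a large $x$, choose $j$ with $q_j^{1/(3d)}<2x\le q_{j+1}^{1/(3d)}$. Then $K=\max\{\lceil x\rceil,q_j^5\}$ is admissible and lies in $[x,x^{16d}]$. This is (A3), which also implies rational independence.
\end{proof}

For $\gamma>0$ let
\[
D_\gamma=\bigl\{\varrho\in[0,1]:\ \|\varrho-\langle k,\alpha\rangle\|\ge\gamma(1+|k|)^{-d-1}\ \text{ for all }k\in\Z^d\bigr\}.
\]
This is a compact subset of $[\gamma,1-\gamma]$, and its measure is at least $1-C_d\gamma$. Put $\varrho(E)=\nu((E,\infty))$. The following is a form of the Dinaburg--Sinai theorem \cite{DS} for Liouvillean frequencies, in the spirit of \cite{AFK,HY,HWZ}. It is proved in the appendix.

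\begin{Proposition}\label{kam}
Let $\alpha$ satisfy {\rm(A3)}, and let $h,\gamma>0$. There is $\epsilon_0>0$ such that, if $\|V\|_h<\epsilon_0$ and $\varrho(E)\in D_\gamma$, then $\sup_{n,\theta}\|S_E(\theta;n)\|<\infty$.
\end{Proposition}

\noindent\textbf{Proof of Theorem \ref{thmmain}.}
Let $V$ and $\theta$ satisfy the conclusions of Theorems \ref{thmloc} and \ref{thmdense}. Let $I$ be an open interval that meets $\Sigma$. By Theorem \ref{thmdense}, the open set $I\cap\{L>0\}$ meets $\Sigma$, so its spectral projection is not zero. By Theorem \ref{thmloc}, it contains an eigenvalue with an exponentially decaying eigenfunction. This proves (1), and shows that $\Sigma_{pp}=\Sigma$.

Choose $\gamma$ with $C_d\gamma<\eta$, take $\epsilon_0$ from Proposition \ref{kam}, and put $\mathcal G=\varrho^{-1}(D_\gamma)$. Since $\nu$ has no atoms, $\mathcal G$ is compact and $\nu(\mathcal G)=|D_\gamma|>1-\eta$. For $E\in\mathcal G$ and every $\theta$, all solutions are bounded. Hence $\mathcal G\subset\Sigma$. By subordinacy theory \cite{GP,DF}, the spectral measures are purely absolutely continuous on the set of energies at which all solutions are bounded. This proves (2).

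Averaging over $\theta$, we see that $\nu|_{\mathcal G}$ is a non-zero absolutely continuous measure carried by $\Sigma_{ac}$. So $\Sigma_{ac}$ has positive Lebesgue measure. \qed

\section{Appendix: Proof of Proposition \ref{kam}}

For a holomorphic function $F$ on a strip, put $F^*(\theta)=\overline{F(\bar\theta)}$ and $F^+(\theta)=F(\theta+\alpha)$. Let $T_KF$ be the sum of the Fourier modes of $F$ with $|k|\le K$. For $0<w\le1$,
\begin{equation}\label{fourier}
|\hat F(k)|\le e^{-2\pi w|k|}\|F\|_w,\qquad\|F-T_KF\|_{w/2}\le Cw^{-d}e^{-wK}\|F\|_w .
\end{equation}

We work with analytic maps $\T^d\to\mathrm{SU}(1,1)$, and write
\[
A=\begin{pmatrix}f&g\\g^*&f^*\end{pmatrix},\quad ff^*-gg^*=1,\qquad R_\varrho=\begin{pmatrix}e^{i\pi\varrho}&0\\0&e^{-i\pi\varrho}\end{pmatrix}.
\]
If $A$ is homotopic to the identity, the M\"obius action of the cocycle $(\alpha,A)$ on the unit circle has a fibered rotation number in $\T$; see \cite{He,JM}. It is invariant under conjugations homotopic to the identity, and it lies within $C\|A-R_\varrho\|_0$ of $\varrho$.

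In the next lemma we first remove the non-resonant off-diagonal modes all at once, as in \cite{HY}. We then solve the diagonal equation on a much thinner strip.

\begin{Lemma}\label{step}
Let $\varrho\in D_\gamma$, let $K\ge K_0(\gamma,d)$ be admissible, and put $w=K^{-1/4}$ and $w'=e^{-2\sqrt K}$. Suppose that $A$ has rotation number $\varrho$ and that $\|A-R_\varrho\|_w\le K^{-2d-4}$. Then there is an analytic map $B:\T^d\to\mathrm{SU}(1,1)$, homotopic to the identity, such that
\[
\|B^{\pm1}\|_0\le1+K^{-1},\qquad\|(B^+)^{-1}AB-R_\varrho\|_{w'}\le e^{-K^{2/3}} .
\]
\end{Lemma}

\begin{proof}
For holomorphic functions $z$ with $\|z\|_w\le1/2$, set
\[
\mathcal F(z)=\frac{fz+g}{g^*z+f^*}-e^{2\pi i\varrho}z,\qquad\mathcal Dz=z^+-e^{2\pi i\varrho}z .
\]
On this ball, both the norm and the Lipschitz constant of $\mathcal F$ are at most $CK^{-2d-4}$. Since $\varrho\in D_\gamma$, the first bound in \eqref{fourier} shows that $\mathcal D^{-1}T_K$ has norm at most $C\gamma^{-1}K^{2d+1}$. The contraction principle gives a solution of $\mathcal Dz=T_K\mathcal F(z)$ with $\|z\|_w\le K^{-2}$. Put
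\[
Z=(1-zz^*)^{-1/2}\begin{pmatrix}1&z\\z^*&1\end{pmatrix},\qquad(Z^+)^{-1}AZ=\begin{pmatrix}\tilde f&\tilde g\\\tilde g^*&\tilde f^*\end{pmatrix}.
\]
Up to a bounded factor, $\tilde g$ equals
\[
fz+g-z^+(g^*z+f^*)=(g^*z+f^*)\bigl(\mathcal F(z)-T_K\mathcal F(z)\bigr).
\]
So $\|\tilde g\|_{w/2}\le C\zeta$ by \eqref{fourier}, where $\zeta=K^{d/4}e^{-K^{3/4}}$.

On the strip of width $w$ we have $\tilde fe^{-i\pi\varrho}=1+O(K^{-2})$. Hence $\tilde f=e^{\chi+i\pi(\varrho+\psi)}$, where $\chi=\chi^*$ and $\psi=\psi^*$ are $O(K^{-2})$ on that strip. The identity $e^{2\chi}=1+\tilde g\tilde g^*$ gives $\|\chi\|_{w/2}\le C\zeta$.

Let $\Psi$ be the real trigonometric polynomial with mean zero that solves $\Psi^+-\Psi=T_K\psi-\hat\psi(0)$. Since $K$ is admissible, $|\hat\Psi(k)|\le e^{\sqrt K}$. On the strip of width $w'$ we therefore have
\[
|\Im\Psi|\le CK^{d+1}e^{\sqrt K}w'\le1 .
\]
Put $B=ZR_\Psi$. On the real torus $R_\Psi$ is unitary, which gives the bound on $B^{\pm1}$. The first row of $(B^+)^{-1}AB$ is
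\[
\Bigl(e^{\chi+i\pi(\varrho+\hat\psi(0)+\psi-T_K\psi)},\quad e^{-i\pi(\Psi+\Psi^+)}\tilde g\Bigr).
\]
Thus $\|(B^+)^{-1}AB-R_{\varrho+\hat\psi(0)}\|_{w'}\le C\zeta$. The rotation number is still $\varrho$, and $\hat\psi(0)=O(K^{-2})$, so $|\hat\psi(0)|\le C\zeta$. Since $C\zeta\le e^{-K^{2/3}}$ for large $K$, the lemma is proved.
\end{proof}

We now prove Proposition \ref{kam}. Let $\varrho=\varrho(E)\in D_\gamma$. For the zero potential, the energy with this value of $\varrho$ is $2\cos\pi\varrho$. The min-max principle therefore gives $|E-2\cos\pi\varrho|\le\|V\|_0$. Put
\[
P=\begin{pmatrix}e^{i\pi\varrho}&e^{-i\pi\varrho}\\1&1\end{pmatrix},\qquad A_1=P^{-1}S_EP .
\]
Then $A_1$ takes values in $\mathrm{SU}(1,1)$, and $\|A_1-R_\varrho\|_h\le C\gamma^{-1}\|V\|_h$. By the relation between the rotation number and the integrated density of states \cite{JM,DF}, the rotation number of $A_1$ is $\varrho$.

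Fix a large admissible $K_1$ with $K_1^{-1/4}\le h$. Choose $\epsilon_0$ so that $C\gamma^{-1}\epsilon_0\le K_1^{-2d-4}$. By (A3), we can choose inductively admissible integers
\[
K_{i+1}\in\bigl[e^{8\sqrt{K_i}},\,e^{8\sigma\sqrt{K_i}}\bigr].
\]
If $K_1$ is large enough, then for all $i$
\[
K_{i+1}^{-1/4}\le e^{-2\sqrt{K_i}},\qquad e^{-K_i^{2/3}}\le K_{i+1}^{-2d-4}.
\]
So Lemma \ref{step} can be applied indefinitely. It produces maps $B_i$ such that $A_{i+1}=(B_i^+)^{-1}A_iB_i$ converges to $R_\varrho$ uniformly on $\T^d$. On $\T^d$, the products $B_1\cdots B_i$ and their inverses are bounded by $C_*=\prod_i(1+K_i^{-1})<\infty$. For fixed $n$ we get
\[
\|A_1(\cdot;n)\|_0\le C_*^2\lim_{i\to\infty}\|A_i(\cdot;n)\|_0=C_*^2 .
\]
Conjugating back by $P$ completes the proof. \qed

\end{document}
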